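\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}\newcommand{\h}{\mathbf h}
\newcommand{\bt}{\mathbf t}\newcommand{\bv}{\mathbf v}
\newcommand{\bc}{\mathbf c}\newcommand{\ba}{\mathbf a}
\newcommand{\bal}{\boldsymbol\alpha}\newcommand{\bga}{\boldsymbol\gamma}
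\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\ve}{\varepsilon}\newcommand{\major}{\mathfrak M}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\meas}{meas}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Forms in many variables with a dominant degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider systems of forms of differing degrees in which the largest
degree $D$ is at least five times the sum of the others. For large $D$
we prove the Hardy--Littlewood formula in $1.998^D$ variables, apart
from the usual allowance for singularities. The base falls to $1.91$
when the other degrees are small. This is an exponential improvement on
results of Browning and Heath-Brown and of Yeon.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

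Our subject is the system of equations
\begin{equation}\label{sys}
F_1(x_1,\dots,x_n)=\dots=F_R(x_1,\dots,x_n)=0,
\end{equation}
where the $F_i$ are integral forms of degrees
$D=d_1>d_2\ge\dots\ge d_R\ge2$. The published treatments of general
systems all require more than $2^D$ variables. We shall lower the base
of this exponential when $D$ dominates the other degrees. The simplest
statement is the following.

\begin{theorem}\label{thm:smooth}
Let $X\subseteq\PP^{n-1}$ be a smooth complete intersection over $\QQ$
of multidegree $(D,d_2,\dots,d_R)$, where $D$ exceeds an absolute
constant and $d_2+\dots+d_R\le D/5$. If
\[n\ge1.998^D,\]
then the Hasse principle, weak approximation and the Manin--Peyre
conjecture hold for $X$. One may replace $1.998$ by $1.95$ if
$d_2+\dots+d_R\le D/10$, and by $1.91$ if $d_2+\dots+d_R\le D/200$.
\end{theorem}

For one nonsingular form, Birch \cite{birch} needed $n>(D-1)2^D$. This
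was refined by Browning and Prendiville \cite{BP}, and Diao and
Wurzinger \cite{DW} have recently reached $n\ge2^{D+1}-3$. Differing
degrees were treated by Schmidt \cite{schmidt}, and much more
efficiently by Browning and Heath-Brown \cite{BHB}. For two forms of
degrees $D>E$, the condition in \cite{BHB} is
\[n>(2+E)(D-1)2^{D-1}+E2^{E-1}.\]
When $D\ge5E$, Yeon \cite{yeon} reduces the right hand side to
$3(D-1)2^{D-1}+(E-1)2^E+1$. Theorem~\ref{thm:smooth} saves an
exponential factor throughout Yeon's range, once $D$ is large. In other
directions, Rydin Myerson \cite{RM} improves the dependence on $R$ for
equal degrees, and Hase-Liu \cite{HL} obtains a bound quadratic in $D$
for hypersurfaces over suitable function fields.

To state the main result we adopt the setting of \cite{BHB}. For each
degree $d$ in \eqref{sys}, let $B_d$ be the dimension of the affine
variety on which the gradients of the forms of degree $d$ are linearly
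dependent, and put $B=\max B_d$. Write
\[\cD=d_1+\dots+d_R,\qquad \cD'=\cD-D,\qquad E=d_2,\]
with $E=0$ if $R=1$. Fix a box $\cB\subseteq[-1,1]^n$, a modulus $M$
and a vector $\mathbf m_0\in\ZZ^n$. Let $N(P)$ count the integer
solutions of \eqref{sys} in $P\cB$ which are congruent to $\mathbf m_0$
modulo $M$. Finally, set
\[h(x)=(1+x)\log_2(1+x)-x\log_2x.\]

\begin{theorem}\label{thm:main}
Let $\kappa\ge\eta\ge0$ and $\mu>0$ satisfy $3\mu+\kappa<1/3$, and let
\begin{equation}\label{c}
c>\max\big\{1-\mu,\ h(3\mu+\kappa)+\max(2\mu,\eta)\big\}.
\end{equation}
Suppose that $D$ is large enough in terms of these four constants, that
$\cD'\le\kappa D$ and $E\le\eta D$, and that $n-B\ge2^{cD}$. Then
\[N(P)=\sigma_\infty\Big(\prod_p\sigma_p\Big)P^{n-\cD}
+O(P^{n-\cD-\delta})\]
for some $\delta>0$, where $\sigma_\infty$ and $\sigma_p$ are the local
densities of \cite[\S2]{BHB}.
\end{theorem}

Thus we can take $c<1$ whenever $h(\kappa)+\eta<1$. For instance, this
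covers one form of degree $D$ together with up to $D/7$ quadratic forms.

To deduce Theorem~\ref{thm:smooth}, take $\kappa=\eta$ to be $1/5$,
$1/10$ or $1/200$, with $\mu=0.002$, $0.043$ or $0.067$ respectively.
Since $h(0.206)<0.796$ and $h(0.229)<0.853$, the maximum in \eqref{c}
is $1-\mu$ each time, and $2^{1-\mu}$ is less than the stated base. By
\cite[\S3]{BHB} the equations for $X$ can be chosen so that $B\le R-1$.
The passage from the asymptotic formula to the three conclusions about
$X(\QQ)$ is given in \cite[\S1]{BHB}.

There is also a consequence for varieties with no prescribed equations,
for which \cite[Theorem~1.1]{BHB} requires
$\dim X\ge(\deg X-1)2^{\deg X}-1$.

\begin{corollary}
Let $X$ be a smooth, geometrically integral projective variety over
$\QQ$ of sufficiently large degree. The conclusions of
Theorem~\ref{thm:smooth} hold if $\dim X\ge1.91^{\deg X}$. If $X$ is not
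a hypersurface in its linear span, then $\dim X\ge1.39^{\deg X}$
suffices.
\end{corollary}

Indeed, it is shown in \cite[\S1]{BHB} that $X$ is a complete
intersection in its span once $\dim X>\deg X(2\deg X-3)$.
Theorem~\ref{thm:smooth} deals with the multidegrees $(D)$ and $(D,2)$,
since $1.39^2>1.91$. In every other case the largest degree is at most
$\frac13\deg X$, and $(\deg X)^22^{\deg X/3}$ variables suffice, by
\cite[Corollary~1.3, Theorem~1.6 and Lemma~3.1]{BHB}.

One would like a bound polynomial in $D$, valid for all systems, and we
fall well short of this. Our argument gains nothing when the top degree
is repeated, or when $\cD'/D$ exceeds the root $0.293\ldots$ of
$h(x)=1$. Moreover the threshold it requires for $D$ is enormous, so
that it says nothing new about small degrees.

\begin{notation}
We write $e(x)=e^{2\pi ix}$ and $e_q(x)=e(x/q)$. The sup-norm is
$|\cdot|$, the distance to the nearest integer is $\|\cdot\|$, and
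$\EE$ denotes an average. Implied constants may depend on $\ve$ and on
all the data in Theorem~\ref{thm:main} other than $P$, but an $O(1)$ in
an exponent is absolute. Results in \cite{BHB} are numbered as in the
arXiv version.
\end{notation}

\section{Overview of the paper}

Put $N=n-B$ and $f_i(\x)=F_i(M\x+\mathbf m_0)$. Write $f=f_1$, and let
$F$ be its leading form. Let
$\cB_1=\{\x:M\x+\mathbf m_0\in P\cB\}$, and for $1<i\le D$ let
$\cB_i=\{\x:|M\x+\mathbf m_0|\le iP\}$. We consider
\[S(\bal)=\sum_{\x}e\big(\alpha_1f_1(\x)+\dots+\alpha_Rf_R(\x)\big),\]
the sum being over one of these boxes. For $\cB_1$ its integral over
$(\RR/\ZZ)^R$ is $N(P)$. Fix $\rho>0$ so small that
\begin{equation}\label{rho}
3\mu+\kappa+3\rho<\tfrac13,\qquad
h(3\mu+\kappa+3\rho)+\max(2\mu,\eta)+3\rho<c,
\end{equation}
and set
\begin{gather*}
T=\lfloor P^{1-1/D}\rfloor,\qquad H=P/T,\qquad k=\lceil\rho D\rceil,\\
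l_0=D-\lceil\mu D\rceil,\qquad \omega=T^{l_0}P^{-D}\ge P^{-\mu D-2}.
\end{gather*}
Note that $\mu<1/9$, $\cD'<D/3$ and $R\le D/6+1$. We call an integer
\emph{smooth} if its prime factors are at most $T$. The major arcs
$\major$ consist of those $\bal$ with $|\alpha_i-a_i/q|\le HP^{-d_i}$
for all $i$, for some $q\le H$ and $\ba\in\ZZ^R$.

In Section~\ref{sec:ES} we difference only $l_0$ times, with shifts
divisible by integers chosen to suit $\alpha_1$. In
Section~\ref{sec:exc} we show that this succeeds unless $\alpha_1$ is
close to a fraction with one of a few small denominators. The
combination of dilated differencing with a second moment estimate is
due to Diao and Wurzinger \cite{DW}. It has antecedents in work of
Heath-Brown \cite{HB}, Marmon \cite{marmon} and Jutila \cite{jutila}.

The difficulty lies with the remaining denominators which are not
smooth. For these we integrate out $\alpha_2,\dots,\alpha_R$, restoring
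the equations of lower degree. We then average over linear spaces
$\x+A\bt$ of a dimension $m$ somewhat larger than $\cD'$. The
coefficients of $f(\x+A\bt)$ of high degree in $\bt$ have low degree in
$\x$, and some of them can be shown to be equidistributed. We have no
control over those of low degree in $\bt$. The main new ingredient is a
maximal inequality, proved in Section~\ref{sec:max}, which gives nearly
square-root cancellation in $\bt$ whatever these may be. It allows
arbitrary weights, and so applies to the sparse set cut out by
$f_2,\dots,f_R$.

The use of shifts and high moments goes back to Vinogradov. The proof
of the maximal inequality also borrows the induction on subvarieties of
Bourgain and Guth \cite{BG}, the greedy encoding of Kleitman and Winston
\cite{KW}, and the tangent space computation in Terracini's lemma.

\section{Geometric considerations}

Let $1\le m\le D$, and put $\cM=\binom{m+D}{D}$ and
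$\Omega=\{1,\dots,T\}^m$. Let $\cP_d$ be the group of polynomials in
$\ZZ[t_1,\dots,t_m]$ of degree at most $d$.

\begin{lemma}\label{lem:A}
There is an integral $n\times m$ matrix $A$ with the following property.
Write $F(\x+A\bt)=\sum_IC_I(\x)\bt^I$. Let $2\le d\le D$, let $p$ be a
large prime, and let $G=\sum_{|I|=D-d}\lambda_IC_I$, with
$\lambda_I\in\FF_p$ not all zero. Then the equations
$\nabla\partial_{\x_1}\cdots\partial_{\x_{d-1}}G=\mathbf0$ in
$\x_1,\dots,\x_{d-1}$ define a variety of codimension at least $N-\cM$.
\end{lemma}

\begin{proof}
Work first in characteristic zero, and fix $\lambda\ne0$. The equations
define a cone in the variables $A,\x_1,\dots,\x_{d-1}$. Choose
$\boldsymbol\tau$ with $\sum\lambda_I\boldsymbol\tau^I/I!\ne0$. On the
subspace where $A$ has columns $\tau_i\z$ and every $\x_i$ equals $\z$,
the equations become $\nabla F(\z)=\mathbf0$. Hence the cone has
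codimension at least $N$. Now let $\lambda$ vary projectively. For
generic $A$, the solutions $(\lambda,\x_1,\dots,\x_{d-1})$ form a
variety of dimension at most $\cM+(d-1)n-N$. This bound persists modulo
all large primes.
\end{proof}

For a polynomial $\phi$ and non-zero scalars $s_1,\dots,s_l$ we write
\[\Phi_{\mathbf s}[\phi](\h,\x)=(s_1\cdots s_l)^{-1}
\Delta_{s_1\h_1}\cdots\Delta_{s_l\h_l}\phi(\x),\]
where $\Delta$ is the forward difference operator.

\begin{lemma}\label{lem:sub}
Let $\phi$ have leading form $F$, and coefficients either in $\ZZ_p$ or
real and $O(1)$. Let $0\le l\le D-2$, $|s_i|\le1$ and $0<\delta\le1$.
Then the set of $(\h,\x)$, integral or $O(1)$ respectively, for which
$|\nabla_\x\Phi_{\mathbf s}[\phi]-\bc|\le\delta$ has measure
$O(\delta^{N/(3D)})$. This is uniform in $p$, $\mathbf s$ and $\bc$.
\end{lemma}

\begin{proof}
We may assume that $\bc\ll1$. By Bertini's theorem, $F$ is nonsingular
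on a rational subspace $W$ of dimension $N$. Replace each $\h_i$ by
$\h_i+\z$ and $\x$ by $\x+\tau\z$, with $\z$ in the unit ball of $W$.
It suffices to bound the measure of the admissible $\z$ for fixed
$\h,\x$. The components of $\nabla_\x\Phi-\bc$ along $W$ are
polynomials $g_1,\dots,g_N$ in $\z$, with bounded coefficients. Their
parts of degree $D-1$ are $\gamma(\tau)\partial_i(F|_W)$, where
\[\gamma(\tau)=(s_1\cdots s_l)^{-1}\Delta_{s_1}\cdots\Delta_{s_l}
\tau^{D-1}.\]
The $(D-1-l)$-th difference of $\gamma$ is $(D-1)!$, so we can choose
$\tau\in\{0,\dots,D\}$ with $|\gamma(\tau)|\gg1$.

The ring $\QQ[\z]$ is free over the ring generated by the
$\partial_i(F|_W)$, with a basis of $(D-1)^N$ forms $u$. By induction on
the degree, there is a linear map of norm $O(1)$ which expresses each
polynomial of degree at most $30DN$ as
$\sum c_{u,\mathbf b}\,ug_1^{b_1}\cdots g_N^{b_N}$. Now
\[(30D)^N>(D-1)^N\binom{11N-1}{N}.\]
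Hence there is a polynomial $G$, of degree less than $30D$ in each
variable and with largest coefficient $1$, such that $c_{u,\mathbf b}=0$
whenever $\sum b_i<10N$. Thus $G\ll\delta^{10N}$ on our set.

It remains to note that $\int|G|^{-1/(30D)}\ll1$. In one variable this
follows by factorising and using H\"older's inequality. The general case
follows on integrating one variable at a time.
\end{proof}

In the next lemma $\ev_\bt\in\Hom(\cP_{k-1},\FF_p)$ denotes evaluation
at $\bt$.

\begin{lemma}\label{lem:grow}
Let $T$ be large, let $p>T$, and let $X\subseteq\Omega$ with $\#X>T^k$.
For $\bt\in X$ let $u_\bt$ be a non-zero vector in a fixed $\FF_p$-space
of dimension at most $4^D$. Then there is a non-empty $X'\subseteq X$
with
\[\dim\langle u_\bt\otimes\ev_\bt:\bt\in X'\rangle
\ge D^{25}\dim\langle u_\bt:\bt\in X'\rangle.\]
\end{lemma}

\begin{proof}
If not, take an ultraproduct of counterexamples with $T\to\infty$. A
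variety of dimension $k-1$ and bounded degree contains $O(T^{k-1})$
points of $\Omega$. We therefore obtain a field $K$ and a set
$X\subseteq K^m$ on which some $k$ coordinates are algebraically
independent. Let $\mathcal R$ be the polynomial ring they generate. It
is enough to find $X'$ in this setting, since a finite subset will have
the same two spans.

Let $U$ be the space of functions on $X$ obtained by applying linear
forms to $u_\bt$. Its $\mathcal R$-torsion subspace $U_0$ is killed by
some non-zero $g\in\mathcal R$. Take $X'=\{\bt\in X:g(\bt)\ne0\}$, which
is non-empty. Any function vanishing on $X'$ is torsion. Let $s_i$ be
the dimension of $U\mathcal R_{\le i}$ modulo torsion. Then the span on
the right has dimension $s_0\ge1$, and that on the left has dimension at
least $s_{k-1}$.

Embed $U\mathcal R$, modulo torsion, in a free module, and consider the
$s_i$ leading monomials of $U\mathcal R_{\le i}$. Apply the
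Loomis--Whitney inequality in each free summand. It shows that these
monomials meet at least $s_i^{1-1/k}$ lines in one of the $k$ coordinate
directions. Multiplication by that coordinate produces a new monomial on
each such line. Since $s_i\le16^D$, we get
$s_{i+1}\ge(1+16^{-1/\rho})s_i$ for $i<k-1$. This suffices for large $D$.
\end{proof}

\begin{lemma}\label{lem:iso}
Consider a system of polynomial congruences modulo $p^\nu$ in variables
$(\y,\z)$. Suppose that $\nu$, the degrees, and the numbers of variables
and congruences are bounded. Call a solution \emph{rigid} if every
vector killed modulo $p^\nu$ by the Jacobian matrix there has $\y$-part
divisible by $p$. Then the rigid solutions give $O(1)$ values of $\y$
modulo $p$, uniformly in $p$ and the coefficients.
\end{lemma}

\begin{proof}
Take an ultraproduct of counterexamples, in which necessarily
$p\to\infty$. By Cohen's structure theorem, the ultraproduct of the
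rings $\ZZ/p^\nu\ZZ$ is $K[u]/(u^\nu)$, with $K$ of characteristic zero.
Expand the variables in powers of $u$. The rigid solutions become the
$K$-points of a constructible set. On each smooth stratum of this set
the map $\y\bmod u$ has zero differential. It therefore takes finitely
many values, which is a contradiction.
\end{proof}

\section{Exponential sums}\label{sec:ES}

Let $s_1,\dots,s_l\le T$ be positive integers. For any real function
$g$ and any box of size $O(P)$, repeated use of van der Corput's
inequality gives
\begin{equation}\label{vdc}
\Big|P^{-n}\sum_\x e(g(\x))\Big|^{2^l}\ll\EE_{|\h_i|<H}
\Big|P^{-n}\sum_{\x\in\cB(\h)}
e\big(\Delta_{s_1\h_1}\cdots\Delta_{s_l\h_l}g(\x)\big)\Big|,
\end{equation}
with certain sub-boxes $\cB(\h)$. The Fourier transforms of their
indicator functions on $\ZZ^n$ have a common majorant, whose integral is
$O((\log P)^n)$. If $l\ge E$, the forms of lower degree disappear. We
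then find that
\begin{equation}\label{vdc2}
|P^{-n}S(\bal)|^{2^l}\ll P^\ve\max_{\bxi}\EE_\h
\Big|P^{-n}\sum_\x w(\x/P)e(\beta\Phi(\h,\x)+\bxi.\x)\Big|,
\end{equation}
where $\beta=\alpha_1s_1\cdots s_l$, $\Phi=\Phi_{\mathbf s}[f]$, and $w$
is a fixed smooth weight of compact support. The polynomial $\Phi$ has
integer coefficients. Moreover
\[\Phi(\h,\x)=P^DT^{-l}\Psi(\h/H,\x/P),\qquad
\Psi=\Phi_{\mathbf s/T}[P^{-D}f(P\,\cdot)],\]
and $\Psi$ has bounded coefficients. By \eqref{c} we have
$N\ge100D^32^{l_0}$. Thus, when $l\le l_0$, a bound $O(H^{-N/(40D)})$ for
the average in \eqref{vdc2} implies that
\begin{equation}\label{small}
S(\bal)\ll P^{n-2D}.
\end{equation}

\begin{lemma}\label{lem:rat}
Suppose that $\|\alpha_1s_1\cdots s_{l_0}-a/r\|\le\omega$, with
$1\le s_i\le T$ and $(a,r)=1$. Suppose also that $r>H^{1/4}$, and that
$r$ is either at most $H$ or a prime at most $P$. Then \eqref{small}
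holds.
\end{lemma}

\begin{proof}
Absorb $e((\beta-a/r)\Phi)$ into the weight and apply Poisson summation.
It then suffices to prove that
\begin{equation}\label{comp}
\EE_\h\big|\EE_{\x\bmod r}\,e_r(a\Phi+\bc.\x)\big|\ll H^{-N/(40D)},
\end{equation}
uniformly in $a$ and $\bc$.

First let the modulus be a large prime $p$. Let $\sigma(\h)$ be the
affine dimension of the singular locus of
$\partial_{\h_1}\cdots\partial_{\h_{l_0}}F$ modulo $p$. Katz's estimate
\cite{katz} bounds the inner average by $O(p^{(\sigma(\h)-n)/2})$. The
pairs $(\h,\x)$ with $\x$ in this locus form a cone of codimension at
least $N$, as we see by intersecting with the diagonal. Hence
$n-\sigma(\h)\le N/2$ only on a variety of bounded degree and
codimension at least $N/2$. The left side of \eqref{comp} is therefore
$O(p^{-N/4}+\min(p,H)^{-N/2})$.

If $r\le H$ we may let $\h$ run over all residues modulo $r$, and the
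average factorises over prime powers. Primes have just been treated. For
$p^\nu$ with $\nu\ge2$, translate $\x$ by multiples of
$p^{\lceil\nu/2\rceil}$. This bounds the factor by the probability that
$p^{\lfloor\nu/2\rfloor}$ divides $a\nabla_\x\Phi+\bc$, which is
$O(p^{-\nu N/(9D)})$ by Lemma~\ref{lem:sub}. The product is
$O(r^{-N/(10D)})$, and \eqref{comp} follows.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $\alpha_1=a/q+\theta$, where $(a,q)=1$, $q$ is smooth and
$\max(q,qP^D|\theta|)\le P^{D/4}$. If $\bal\notin\major$ then
\eqref{small} holds.
\end{lemma}

\begin{proof}
Suppose first that $q>H^{1/4}$. Then $q$ has a divisor $r>H^{1/4}$ which
is either prime or at most $H^{1/2}$. By merging factors for as long as
possible, we can write $q/r$ as a product of at most
$2\log_Tq+1\le l_0$ integers, none exceeding $T$. Now
Lemma~\ref{lem:rat} applies.

Suppose next that $q\le H^{1/4}<P^D|\theta|$. Take $s_1=\dots=s_E=T$ and
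$s_i=1$ for $E<i\le l$, where $l\le l_0$ is chosen so that
\[H^{1/4}<\Lambda:=P^D|\theta|T^{E-l}\le TH^{1/4}.\]
Then $\beta\Phi=aT^E\Phi/q\pm\Lambda\Psi$. In \eqref{vdc2} replace $\x$
by $\x+q\y$, and average smoothly over $|\y|\le Y=P/(q\Lambda^{1/2})$.
The rational part of the phase does not depend on $\y$. The non-linear
terms in the rest form a bounded polynomial in $\y/Y$. By Poisson
summation, the average over $\y$ is negligible unless
\[\|\pm q\Lambda P^{-1}\nabla\Psi+q\bxi\|\le H^{1/100}/Y,\]
the gradient being taken in the last $n$ variables. Since
$q\Lambda/P\le H^{-1/2}$, this forces $\nabla\Psi-\bc\ll H^{-1/9}$, for
a vector $\bc$ independent of $\h$ and $\x$. Moving $(\h,\x)$ within a
unit cube changes $\nabla\Psi$ by $O(1/H)$. Hence, by
Lemma~\ref{lem:sub}, the proportion of such $(\h,\x)$ is
$O(H^{-N/(27D)})$, and \eqref{small} holds.

In the remaining case $q\le H^{1/2}$ and $\|q\alpha_1\|\le H^{1/2}P^{-D}$.
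Write $|S(\bal)|=P^nL$. We use \cite[Lemma~6.1]{BHB}, which says the
following. Suppose that $r_d\ge1$ of the forms have degree $d$, that
$q\le Q$, and that $\|q\alpha_i\|\le QP^{-d_i}$ whenever $d_i>d$. Then
either $L^{2^{d-1}}\le(Q/P)^{n-B_d}(\log P)^{n+1}$, or there is a
\[q^*\le Q^*=\big((\log P)^{n+1}L^{-2^{d-1}}\big)^{(d-1)r_d/(n-B_d)}
\log P\]
with $\|qq^*\alpha_i\|\le QQ^*P^{-d}$ whenever $d_i=d$. Apply this to the
degrees $d\le E$ in decreasing order. If $L\ge P^{-2D}$, then the product
of all the $Q^*$ is at most $H^{1/4}$, and the first alternative never
occurs. This would place $\bal$ in $\major$.
\end{proof}

\section{The exceptional frequencies}\label{sec:exc}

Fix a prime $r\in(H/2,H]$. Let $\cE(l,\delta)$ be the set of
$\alpha\in\RR/\ZZ$ such that $\|\alpha s_1\cdots s_l-1/r\|>\delta$ for
all positive integers $s_i\le T$, and put $\cE=\cE(l_0,\omega)$. By
Lemma~\ref{lem:rat}, \eqref{small} holds whenever $\alpha_1\notin\cE$.
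Define
\[Q(\alpha)=\min_{q\ge1}\max(q,P^D\|q\alpha\|),\]
and let $q(\alpha)$ be the least $q$ attaining the minimum. The
corresponding fraction $a/q$ is reduced. Dirichlet's theorem gives
$Q(\alpha)\le P^{D/2}$.

\begin{lemma}\label{lem:exc}
For $Q\ge2$ let $\cQ=\{q(\alpha):\alpha\in\cE,\ Q/2<Q(\alpha)\le Q\}$.
Then $Q\,\#\cQ\ll P^{2\mu D+6}$.
\end{lemma}

\begin{proof}
Let $w\ge0$ be a smooth bump function on $\RR/\ZZ$, of mean $1$ and
supported in $[-\omega/2,\omega/2]$. The function
$\EE_{\mathbf s}\,w(\alpha s_1\cdots s_l-1/r)$ has mean $1$, and it
vanishes on $\cE(l,\omega/2)$. Parseval's identity and the divisor bound
show that its variance is $O(P^\ve T^{-l}\omega^{-1})$. Hence
\begin{equation}\label{meas}
\meas\cE(l,\omega/2)\ll P^\ve T^{-l}\omega^{-1}.
\end{equation}

Let $\alpha$ give rise to $q\in\cQ$, and let $l$ be maximal with
$T^l\le Q/2$. Then $l\le l_0$. There are $\gg T^lP^{-\ve}$ integers $s$
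which are coprime to $q$ and are products of $l$ factors at most $T$.
The intervals of length $T^lP^{-D}$ centred at the points $s\alpha$ all
lie in $\cE(l_0-l,\omega/2)$. They are disjoint, because
$0<|s-s'|<Q(\alpha)$ implies that $\|(s-s')\alpha\|\ge Q(\alpha)P^{-D}$.
Comparison with \eqref{meas} gives $T^l\ll P^{2\ve}\omega^{-2}$, whence
$Q\ll P^{2\mu D+6}$.

In particular $Q^4=o(P^D)$. Each interval lies within $O(Q^2P^{-D})$ of
a reduced fraction with denominator $q$, so intervals belonging to
different $q$ are also disjoint. The same comparison now gives
$T^l\#\cQ\ll P^{2\ve}\omega^{-2}$, and the lemma follows.
\end{proof}

\section{A maximal inequality}\label{sec:max}

The forms $F_i$ play no part in this section, and the implied constants
depend only on $D$.

\begin{lemma}\label{lem:max}
Let $0\le d\le D$ and $1<q\le T^D$, where every prime factor of $q$
exceeds $T$. For $\bt\in\Omega$ let $b_\bt:\ZZ/q\ZZ\to\mathbb C$ satisfy
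$\EE_{z\bmod p}\,b_\bt(u+zq/p)=0$, for all $u$ and all $p\mid q$. Put
\[V(\phi)=\sum_{\bt\in\Omega}\Big(|b_\bt(\phi(\bt))|^2+
\sum_{p\mid q}\EE_{z\bmod p}|b_\bt(\phi(\bt)+zq/p)|^2\Big).\]
Then, for all but a proportion $O(T^{-D^{10}})$ of the
$\gamma\in\cP_{d+k}$ modulo $q$,
\[\sum_{\bt\in\Omega}b_\bt(\phi(\bt))\ll T^{k/2+1}V(\phi)^{1/2}
\qquad\text{for every }\phi\in\gamma+\cP_d.\]
\end{lemma}

Write $\Sigma(X)=\sum_{\bt\in X}b_\bt(\phi(\bt))$. We shall construct a
tree of subsets $X$, independent of $\phi$, and bound each $\Sigma(X)$
in terms of the sums over its children.

\subsection*{The tree}
For $X\subseteq\Omega$ let $\ell(X)$ be the length of the image of
$\cP_d$ in $(\ZZ/q\ZZ)^X$. The tree is built in \emph{stages}. A stage
starts from a non-empty set $X_0$, the first being $\Omega$. Put
$\ell=\ell(X_0)$. Counted with multiplicity, $q$ has fewer than $D$ prime
factors. We may therefore fix $p^\nu\,\|\,q$ such that the $p$-torsion of
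the image has dimension at least $\ell/D$. Let
\[\cG_0=\{g\in\cP_d:\ q\mid pg(\bt)\text{ for all }\bt\in X_0\}.\]
The nodes of the stage are pairs $(X,\cG)$, where $X\subseteq X_0$ and
$\cG$ is a subgroup of $\cG_0$. The first node is $(X_0,\cG_0)$.

Given a node, let $\cG\cP_k$ be the group generated by the products of
elements of $\cG$ and $\cP_k$. Let $J_\bt(\cG)$ be the image of $\cG$ in
$(\ZZ/p^\nu\ZZ)^{m+1}$ under $g\mapsto(g(\bt),\nabla g(\bt))$. For
$\bt\in X$ let $U_\bt$ be the set of maps
$\lambda:\cG\cP_k\to\ZZ/p^\nu\ZZ$ of the shape
\begin{equation}\label{lam}
\lambda(g)=c_0g(\bt)+\bv.\nabla g(\bt)
\end{equation}
for which $p\lambda$ vanishes on $\cG$. By the product rule $p\lambda$
then vanishes identically. Thus we may view $\lambda$ as taking values
in $\FF_p$, and $U_\bt$ is an $\FF_p$-space of dimension at most $m+1$.
It contains evaluation at $\bt$. We call the restrictions to $\cG$ of
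elements of the $U_\bt$ \emph{local functionals}.

Let $Z$ be the set of $\bt\in X$ at which all of $\cG$ vanishes modulo
$p^\nu$, and put $X^*=X\setminus Z$. One child of our node is $Z$, which
starts a new stage. There is a further child $(X_W,\cG_W)$, in the same
stage, for each space $W$ spanned by at most $\ell/D^4$ local
functionals. Here $\cG_W\subseteq\cG$ is the common kernel of $W$, and
\[X_W=\{\bt\in X^*:J_\bt(\cG_W)\ne J_\bt(\cG)\}.\]
Empty sets are discarded.

The group $J_\bt$ has length less than $D^2$, and shrinks at each step
within a stage. So a stage has depth less than $D^2$, and
$[\cG_0:\cG]\le p^{\ell/D^2}$ throughout. The image of $\cG$ in
$(\ZZ/q\ZZ)^{X_0}$ therefore has length at least $\ell/(2D)$. It vanishes
on $Z$, whence $\ell(Z)\le(1-1/(2D))\ell$. Since $\ell(\Omega)\le D4^D$,
the whole tree has depth at most $D^5$.

\subsection*{Counting nodes}
We claim that $O(T^{D^{10}\ell})$ sets $X_0$ with $\ell(X_0)=\ell$ can
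start a stage. If $2m+2$ elements of a group $\cG$ are chosen at random
modulo $p^\nu$, their images fail to generate $J_\bt(\cG)$ with
probability at most $p^{-m-1}<T^{-m}$. Hence one choice works for all
$\bt\in\Omega$. Each condition imposed on the way to $X_0$ is thus
determined by its type, a prime, and the values modulo $q$ at $\bt$ of
at most $4(m+1)^2$ elements of $\cP_d$. At most $D^8$ polynomials occur
altogether.

Choose at most $\ell$ points of $X_0$ such that any element of $\cP_d$
vanishing modulo $q$ at them vanishes on $X_0$. Let
$\overline X\supseteq X_0$ be the common zero set in $\Omega$ of all such
elements. The group $\cP_d$ has at most $q^\ell$ restrictions to
$\overline X$. The set $X_0$ is determined, up to $O(1)$ possibilities,
by the chosen points and the restrictions of our $D^8$ polynomials. This
proves the claim.

There are at most $T^{D^3}$ expressions \eqref{lam}. Hence a stage has
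$O(T^{D^3\ell})$ nodes, and at each node there are $O(T^{D^3\ell})$
increasing chains of admissible spaces $W$ of any bounded length.

\subsection*{Expanding a power}
Fix a node and put $r=D^{18}\ell$. We read a tuple in $(X^*)^r$ from left
to right, and \emph{defer}, \emph{accept} or \emph{reject} each entry.
The state of this procedure depends only on the entries accepted so far,
and consists of three spaces.

The first is the sum $\cL$ of the spaces $U_\bt$ for the accepted $\bt$.
The second is the subspace $\cL'$ of $\Hom(\cG,\FF_p)\otimes\cP^*$, where
$\cP^*=\Hom(\cP_{k-1},\FF_p)$, spanned by the bilinear maps
\[(g,g')\mapsto\lambda(gg'y),\qquad\lambda\in\cL,\quad
y\in\{1,t_1,\dots,t_m\}.\]
The third is a space $W$ spanned by local functionals, initially zero.
After each acceptance we enlarge it, by a fixed rule, to a maximal such
space satisfying
\begin{equation}\label{W}
\dim\big(\cL'\cap(W\otimes\cP^*)\big)\ge D^{25}\dim W.
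\end{equation}
Since $\dim\cL'\le(m+1)^2r$, we always have $\dim W\le\ell/D^4$. The next
entry $\bt$ is deferred if $\bt\in X_W$. Otherwise it is accepted if
$U_\bt\cap\cL=0$, and rejected if not.

In any state at most $T^k$ points would be rejected. To see this, let
$\boldsymbol\tau$ be such a point, and take a non-zero
$\lambda\in U_{\boldsymbol\tau}\cap\cL$, written as in \eqref{lam}. If
$p\mid\bv$ then $\lambda(gg')=\lambda(g)g'(\boldsymbol\tau)$. If
$p\nmid v_i$ then
\[\lambda(gg'(t_i-\tau_i))=v_ig(\boldsymbol\tau)g'(\boldsymbol\tau).\]
Either way, $u_{\boldsymbol\tau}\otimes\ev_{\boldsymbol\tau}\in\cL'$ for
some non-zero local functional $u_{\boldsymbol\tau}$ at
$\boldsymbol\tau$. It does not lie in $W$, since
$\boldsymbol\tau\notin X_W$. If there were more than $T^k$ such points,
we could apply Lemma~\ref{lem:grow} to the $u_{\boldsymbol\tau}$ modulo
$W$. Adjoining those with $\boldsymbol\tau\in X'$ would enlarge $W$ and
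preserve \eqref{W}, contrary to maximality.

Now expand $\Sigma(X^*)^r$. Fix the positions of the $r_1$ deferred,
$r_2$ accepted and $r_3$ rejected entries, and the chain $\mathbf W$ of
spaces which arises. Each deferred entry runs freely over a child $X_W$.
For a list $\mathbf C$ of rejected entries, put
\[\mathcal T(\mathbf W,\mathbf C)=\sum\prod_{i=1}^{r_2}
b_{\bt_i}(\phi(\bt_i)),\]
the sum being over the compatible lists $(\bt_i)$ of accepted entries.
Let $\Sigma_{\max}$ be the largest $|\Sigma(X_W)|$. By Cauchy's
inequality, the tuples with the given positions contribute
\begin{equation}\label{expand}
\ll\Sigma_{\max}^{r_1}\big(T^{D^3\ell}V(\phi)^{r_3}\big)^{1/2}
\Big(\sum_{\mathbf W,\mathbf C}|\mathcal T(\mathbf W,\mathbf C)|^2
\Big)^{1/2}.
\end{equation}

\subsection*{The mean square}
Replace $\phi$ by $\phi+g$, with $g$ uniform in $\cG\cP_k$ modulo $q$.
On $X$ the values of $g$ are multiples of $q/p$. Hence
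\[b_\bt(\phi(\bt)+g(\bt))=\sum_{a=1}^{p-1}w(\bt,a)e_q(ag(\bt))\]
for certain coefficients $w(\bt,a)$. The quantity
$V_p=\sum_{\bt\in X}\sum_a|w(\bt,a)|^2$ is constant on the coset
$\phi+\cG\cP_k$, and is at most $V(\phi)$.

We claim that any character of $\cG\cP_k$ has $O(1)$ representations as
$g\mapsto e_q(\sum a_ig(\bt_i))$, with $(\bt_i)$ an accepted list and
$1\le a_i<p$. Each representation solves a fixed system of congruences
modulo $p^\nu$. These prescribe $\sum a_ig(\bt_i)$ for $g$ in a basis of
$\cG\cP_k$, and require that $pg(\bt_i)\equiv0$ for $g$ in a basis of
$\cG$. A vector $(c_i,\bv_i)$ in the kernel of the Jacobian matrix gives
elements
\[\lambda_i(g)=c_ig(\bt_i)+a_i\bv_i.\nabla g(\bt_i)\]
of $U_{\bt_i}$ whose sum is zero. The acceptance rule forces every
$\lambda_i$ to vanish. Choose $g\in\cG$ with $p^\nu\nmid g(\bt_i)$, and
apply $\lambda_i$ to the products of $g$ with linear polynomials
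vanishing at $\bt_i$. This shows that $p\mid\bv_i$. Since $p>T$,
Lemma~\ref{lem:iso} leaves $O(1)$ choices for $(\bt_i)$. The evaluations
at the $\bt_i$ are independent, so the $a_i$ are then determined. This
proves the claim.

Each accepted list is compatible with one $\mathbf W$ and at most
$T^{kr_3}$ lists $\mathbf C$. By orthogonality, the mean of
$\sum|\mathcal T|^2$ over the coset is therefore
$O(T^{kr_3}V_p^{r_2})$. It follows that
\begin{equation}\label{markov}
\sum_{\mathbf W,\mathbf C}|\mathcal T(\mathbf W,\mathbf C)|^2\le
T^{D^{11}\ell+kr_3}V_p^{r_2}
\end{equation}
for all but a proportion $O(T^{-D^{11}\ell})$ of the $\phi\in\cP_{d+k}$
modulo $q$.

Whether \eqref{markov} holds depends only on $\phi|_{X_0}$, and $\cP_d$
has at most $q^\ell$ restrictions to $X_0$. We sum the exceptional
probabilities over these restrictions, over the nodes, and over
$\ell\ge1$. Outside a proportion $O(T^{-D^{10}})$ of the $\gamma$, the
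bound \eqref{markov} then holds at every node, for every
$\phi\in\gamma+\cP_d$. For such $\phi$ we deduce from \eqref{expand} that
\[\Sigma(X)\ll|\Sigma(Z)|+T^{D^{-7}}
\max\big(\Sigma_{\max},\,T^{k/2}V(\phi)^{1/2}\big).\]
As the tree has depth at most $D^5$, Lemma~\ref{lem:max} follows.

\section{Averaging over linear spaces}

Let $\mathcal Y$ be the set of integer zeros of $f_2,\dots,f_R$, and put
\[S_i(\alpha)=\sum_{\x\in\mathcal Y\cap\cB_i}e(\alpha f(\x)).\]
This is the integral of $S(\bal)$ over $\alpha_2,\dots,\alpha_R$. Given
$\Theta\ge P^{-D}$, define
\begin{align*}
I_i(q)&=P^{\cD-n}\sum_{\substack{a\bmod q\\(a,q)=1}}
\int_{-\Theta}^{\Theta}|S_i(a/q+\theta)|\,d\theta,\\
\pi_i(q)&=1+q\Theta P^{\cD-n}\max_{u,y}
\#\Big\{\x\in\mathcal Y\cap\cB_i:
\begin{array}{l}f(\x)\equiv u\bmod q\\|f(\x)-y|\le1/\Theta\end{array}
\Big\}.
\end{align*}

\begin{lemma}\label{lem:plane}
Suppose that $q$ is not smooth and that $q\Theta P^D\le Q\le P^{D/4}$.
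Let $m,j\le D$ be positive integers with
\begin{equation}\label{mj}
j-k\ge\max(2\log_TQ+4,\,E+1),\qquad N\ge D^32^j\cM.
\end{equation}
Then $I_i(q)\ll\Xi\,\pi_{i+1}(q)^{1/2}$ for integers $1\le i<D$, where
\[\Xi=T^{(k-m)/2+2}P^{\cD'/2}Q^{1/2}.\]
\end{lemma}

\begin{proof}
Write $q=q_0q_1$, where $q_0$ is the largest smooth divisor of $q$. With
$A$ as in Lemma~\ref{lem:A}, put
\[f(\x+A\bt)=\sum_Ic_I(\x)\bt^I,\]
and let $\x$ be uniform in $\cB_{i+1/2}\cap\ZZ^n$. Call $I$ a
\emph{middle index} if $D-j<|I|\le D-j+k$, and let $\cM'$ be the number
of these. Let $\mathfrak d(\x)$ record
\begin{itemize}
\item the $c_I(\x)$ with $|I|>D-j+k$, and the coefficients of the
polynomials $f_2(\x+A\bt),\dots,f_R(\x+A\bt)$;
\item the numbers $c_I(\x)\bmod q_0$ and
$\lfloor\Theta T^{|I|}c_I(\x)\rfloor$, for all $I$.
\end{itemize}
It takes $O(P^{2D\cM})$ values. We claim that there are weights
$\varpi(\mathfrak d)$, with sum $O(1)$, such that for all $\mathfrak d$
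and all residues $\gamma_I$,
\begin{equation}\label{equi}
\operatorname{Prob}\big(\mathfrak d(\x)=\mathfrak d,\
c_I(\x)\equiv\gamma_I\bmod q_1\text{ for middle }I\big)
\le\varpi(\mathfrak d)q_1^{-\cM'}.
\end{equation}

Majorise the conditions on integer parts by translates of a non-negative
Schwartz function whose Fourier transform is supported in $[-1,1]$. Then
expand every condition in characters. The trivial character modulo $q_1$
gives an acceptable term. It is enough to bound each other term by
$O(P^{-3D\cM})$. Such a term is an average over $\x$ with phase
\[g_1/q_1+g_0/q_0+g_2+g_3.\]
Here $g_0$ is integral, $g_2$ has derivatives of order $s$ of size
$O(\Theta P^{D-s})$, and $g_3$ is real of degree less than $j-k$. The
polynomial $g_1$ is a combination of the middle $c_I$, with coefficients
not all divisible by $q_1$. Discarding those which are divisible, we may
suppose that its leading form is $G=\sum_{|I|=D-d}\lambda_IC_I$, where
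$j-k\le d<j$.

Apply \eqref{vdc}, first with at most $2\log_Tq_0+1$ factors $s_\iota$
whose product is $q_0$, and then $\lceil\log_T(\Theta P^D)\rceil$ times
with $s_\iota=1$. After these $l$ steps the term $g_0/q_0$ is integral,
and $g_2$ has derivatives $O(P^{-s})$. The rest of the phase has degree
$d'=d-l\ge\log_Tq_1+2$, and leading form
\[G'=q_0q_1^{-1}\partial_{\h_1}\cdots\partial_{\h_l}G.\]
We now use Weyl's inequality in the form \cite[Lemma~4.1]{BHB}, with
$q=\varphi=1$ and $K=T$ in the notation there. It bounds the
$2^{d'-1}$-th power of the average over $\x$ by $O((\log P)^n)$ times the
proportion of $\x_1,\dots,\x_{d'-1}\ll H$ for which
\[\|\nabla\partial_{\x_1}\cdots\partial_{\x_{d'-1}}G'\|\le
P^{-1}T^{1-d'}.\]
The right hand side is less than $1/q_1$, so this vector is integral.
Choose $p^\nu\,\|\,q_1$ not dividing all the $\lambda_I$, and remove
their common power of $p$. The variables
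$\h_1,\dots,\h_l,\x_1,\dots,\x_{d'-1}$ then lie on one of the varieties
in Lemma~\ref{lem:A}. Since $p>T$, this has probability $O(H^{\cM-N})$.
By H\"older's inequality our term is $O(P^\ve H^{(\cM-N)/2^{d-1}})$. In
view of \eqref{mj}, this proves \eqref{equi}.

For suitable $z(a,\theta)$ of modulus $1$ we have
\[I_i(q)=P^{\cD'-n}\sum_{\x\in\mathcal Y\cap\cB_i}b^{(0)}(f(\x),f(\x)),\]
where
\[b^{(s)}(u,y)=P^D\sum_{(a,q)=1}\int_{-\Theta}^\Theta
z(a,\theta)(\theta/\Theta)^se_q(au)e(\theta y)\,d\theta.\]
Replace $\x$ by $\x+A\bt$ and average over $\bt\in\Omega$. We remove the
condition $\x+A\bt\in\cB_i$ by Fourier inversion. This costs a factor
$O((\log P)^n)$ and introduces a twist $e(\bxi.A\bt)$. Put
\[y(\bt)=\Theta^{-1}\sum_I\lfloor\Theta T^{|I|}c_I(\x)\rfloor(\bt/T)^I.\]
Then $e(\theta(f(\x+A\bt)-y(\bt)))$ is a power series in $\theta/\Theta$
and $\bt/T$, whose coefficients have a summable majorant independent of
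$\x$ and $P$. Hence
\begin{equation}\label{Ii}
I_i(q)\ll P^{\cD'+\ve}T^{-m}\sup_{\bxi,s,J}\EE_\x|\Sigma_\x|,
\end{equation}
where
\[\Sigma_\x=\sum_{\substack{\bt\in\Omega\\\x+A\bt\in\mathcal Y}}
e(\bxi.A\bt)(\bt/T)^Jb^{(s)}\big(f(\x+A\bt),y(\bt)\big).\]

Once $\mathfrak d(\x)$ is fixed, each summand is a fixed function of the
residue modulo $q_1$ of $\sum_{|I|\le D-j+k}c_I(\x)\bt^I$. These
functions satisfy the hypothesis of Lemma~\ref{lem:max}, because
$(a,q)=1$. We apply that lemma with modulus $q_1$ and $d=D-j$. Its
exceptional set depends only on the middle coefficients. By
\eqref{equi}, therefore, $\Sigma_\x\ll T^{k/2+1}V^{1/2}$ outside an event
of probability $O(T^{-D^{10}})$. This event is negligible, since
$b^{(s)}\ll Q$.

To estimate $V$, partition $\RR$ into intervals $\mathcal I$ of length
$1/\Theta$. The function $b^{(s)}$ has frequencies in $[-\Theta,\Theta]$,
so that the Sobolev inequality and Plancherel's theorem give
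\[\sum_{u\bmod q}\sum_{\mathcal I}\sup_{y\in\mathcal I}|b^{(s)}(u,y)|^2
\ll\Theta\sum_{u\bmod q}\int_\RR|b^{(s)}(u,y)|^2dy\ll(q\Theta P^D)^2.\]
We have $\x+A\bt\in\cB_{i+1}$ and $y(\bt)=f(\x+A\bt)+O(1/\Theta)$. It
follows that
\[\EE_\x V\ll T^mP^{-\cD'}Q\,\pi_{i+1}(q).\]
We insert this into \eqref{Ii}, using Cauchy's inequality, to complete
the proof.
\end{proof}

\begin{lemma}\label{lem:I}
If the hypotheses of Lemma~\ref{lem:plane} hold and $\Xi\le1$, then
$I_1(q)\ll\Xi P^3$.
\end{lemma}

\begin{proof}
A majorant of the kind used above shows that
$\pi_i(q)\ll1+\sum_{q'\mid q}I_i(q')$. If $q'$ is smooth, then
Lemma~\ref{lem:smooth} gives
\[I_i(q')\ll1+P^{\cD}\meas\major\ll H^{2R+1}\ll P.\]
Otherwise Lemma~\ref{lem:plane} applies to $q'$, and
$\pi_{i+1}(q')\le\pi_{i+1}(q)$. Thus
$\pi_i(q)\ll P^2\pi_{i+1}(q)^{1/2}$. Starting from the trivial bound
$\pi_D(q)\ll P^{2D}$, we reach $\pi_2(q)\ll P^5$. One more application of
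Lemma~\ref{lem:plane} gives the result.
\end{proof}

\section{The minor arc contribution}

We return to the box $\cB_1$. Let $\mathfrak N$ be the set of
$\alpha\in\cE$ for which $q(\alpha)$ is not smooth. By
Lemma~\ref{lem:exc}, every $\alpha\in\cE$ has $Q(\alpha)\le P^{D/4}$.
Lemmas~\ref{lem:rat} and \ref{lem:smooth} therefore give \eqref{small}
whenever $\bal\notin\major$ and $\alpha_1\notin\mathfrak N$. If
$\bal\in\major$ then $Q(\alpha_1)\le H^2<T$, so that
$\alpha_1\notin\mathfrak N$. Hence
\begin{equation}\label{split}
N(P)=\int_{\major}S(\bal)\,d\bal+\int_{\mathfrak N}S_1(\alpha)\,d\alpha
+O(P^{n-2D}).
\end{equation}

Consider the part of $\mathfrak N$ on which $Q/2<Q(\alpha)\le Q$. Define
$\nu$ by $P^{\nu D}=\max(Q,P^{\mu D})$. By Lemma~\ref{lem:exc} we may
assume that $\nu\le2\mu+7/D$. Together with the trivial bound
$\#\cQ\le Q$, that lemma also gives
\[\#\cQ\ll P^{(2\mu-\nu)D+6}.\]
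We choose
\[m=\lfloor(4\mu-\nu+\kappa+3\rho)D\rfloor,\qquad
j=\lceil(\max(2\nu,\eta)+2\rho)D\rceil.\]
The first condition in \eqref{mj} holds for large $D$. For the second we
use the inequality $\cM\le2^{Dh(m/D)}$. Since
$h'(x)=\log_2(1+1/x)>2$ for $x<1/3$, the quantity
\[h(4\mu-\nu+\kappa+3\rho)+\max(2\nu,\eta)\]
is largest at $\nu=\mu$. The second condition thus follows from
\eqref{rho}.

With these choices $\Xi\le P^{(\nu-2\mu-\rho)D+O(1)}\le1$. We apply
Lemma~\ref{lem:I} to each non-smooth $q\in\cQ$, taking
$\Theta=Q/(qP^D)$. This part of $\mathfrak N$ then contributes
\[\ll P^{n-\cD+3}\,\Xi\,\#\cQ\ll P^{n-\cD-\rho D+O(1)}.\]
On summing over dyadic $Q$, we find that the last two terms in
\eqref{split} are $O(P^{n-\cD-1})$.

\section{The major arc contribution}

Define
\[S(\ba,q)=\sum_{\x\bmod q}e_q\Big(\sum_ia_if_i(\x)\Big),\qquad
J(\bga)=\int_{\cB}e\Big(\sum_i\gamma_iF_i(\x)\Big)d\x.\]
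For $\alpha_i=a_i/q+\gamma_iP^{-d_i}$ one has the standard approximation
\begin{equation}\label{approx}
S(\bal)=(qM)^{-n}P^nS(\ba,q)J(\bga)+O\big(q(1+|\bga|)P^{n-1}\big),
\end{equation}
as in \cite[\S8]{BHB}. Following that paper, we bound the local factors
by using \eqref{approx} with auxiliary values of $P$.

Let $q$ be large, with $\gcd(q,\ba)=1$. Take $\cB=[-1,1]^n$ and
$P=(q/2)^D$. Then $H<q\le T$ and $\ba/q\notin\major$, so that
Lemma~\ref{lem:smooth} gives $q^{-n}S(\ba,q)\ll q^{1-D}$. Similarly, for
the original box and large $|\bga|$, take $P=(|\bga|/2)^D$. The point
$(\gamma_iP^{-d_i})$ lies outside $\major$, and we obtain
$J(\bga)\ll|\bga|^{1-D}$.

Since $R\le D/6+1$, the singular series and singular integral converge
absolutely, and truncating them at $H$ costs $O(H^{-1})$. The singular
series equals $\prod_p\sigma_p$ by multiplicativity. The arcs around
distinct points $\ba/q$ are disjoint, and
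$\meas\major\ll H^{2R+1}P^{-\cD}$. Integrating \eqref{approx}, we
conclude that
\[\int_\major S(\bal)\,d\bal=P^{n-\cD}\Big(\sigma_\infty\prod_p\sigma_p
+O(H^{-1}+H^{2R+3}P^{-1})\Big).\]
The error term here is $O(P^{-1/D})$. In view of \eqref{split}, this
proves Theorem~\ref{thm:main}.

\end{document}
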